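\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\title[]{Sharp Partial Regularity for the Complex Lagrangian Phase and Monge-Amp\`ere Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\la}{\lambda}
\newcommand{\del}{\partial}
\newcommand{\ij}{_{i\bar j}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\osc}{osc}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\begin{abstract}
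We consider weak solutions in $\C^n$ of the Lagrangian phase equation with smooth supercritical phase, and of the complex Monge-Amp\`ere equation with smooth positive density. We prove that every H\"older continuous solution is smooth outside a closed set of zero $(2n-1)$-dimensional Hausdorff measure. The exponent $2n-1$ is optimal. Continuity alone is not enough: we construct continuous solutions whose singular set has Hausdorff dimension $2n$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the singularities of weak solutions to two equations on a domain $\Omega\subset\C^n$, $n\geq2$. Let $\la_1\geq\dots\geq\la_n$ be the eigenvalues of the complex Hessian $u\ij$. The first is the Lagrangian phase equation with supercritical phase,
\begin{equation}\label{eq:L}
F(u\ij):=\sum_{i=1}^n\arctan\la_i=h(z),\qquad (n-2)\frac\pi2<h<n\frac\pi2 .
\end{equation}
The second is the complex Monge-Amp\`ere equation for a plurisubharmonic (psh) function,
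\begin{equation}\label{eq:MA}
\det u\ij=f(z),\qquad f>0 .
\end{equation}
Throughout, $h$ and $f$ are smooth, and a solution is a continuous viscosity solution. For \eqref{eq:MA} this is the same as a continuous solution in the sense of Bedford-Taylor \cite{BT,EGZ}. The \emph{singular set} $S(u)$ is the complement of the largest open set on which $u$ is smooth.

For constant $h$, equation \eqref{eq:L} is the local form of the deformed Hermitian-Yang-Mills equation \cite{LYZ,CJY}. Collins-Picard-Wu \cite{CPW} solved the Dirichlet problem for \eqref{eq:L} in the smooth category, given a subsolution. Rough boundary data lead to viscosity solutions \cite{DDT}, and one would like to know how regular these are in the interior. In the real setting with constant supercritical phase they are analytic, by the estimate of Wang-Yuan \cite{WY}.

The complex setting is different. If $n=2$ and $h$ is constant, then $u$ solves \eqref{eq:L} exactly when $(u+|z|^2\cot h)\sin h$ solves \eqref{eq:MA} with $f=1$. B\l ocki's solution $2(1+|z_1|^2)|z_2|$ of the latter equation \cite{Bl} is singular along a line. The question is therefore how large $S(u)$ can be. Our main result is the following.

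\begin{thm}\label{thm:main}
Let $u$ be a solution of \eqref{eq:L} or \eqref{eq:MA} in $\Omega\subset\C^n$ which is locally H\"older continuous, with any positive exponent. Then
\[
\cH^{2n-1}(S(u))=0 .
\]
\end{thm}

H\"older continuity is inherited from the boundary data, so we obtain

\begin{cor}\label{cor:dir}
Let $\Omega$ be a smooth, bounded, strictly pseudoconvex domain, and let $h\in C^\infty(\overline\Omega)$ take values in $((n-2)\frac\pi2,n\frac\pi2)$. For every H\"older continuous $\varphi$ on $\del\Omega$, equation \eqref{eq:L} has a unique solution $u\in C(\overline\Omega)$ with $u|_{\del\Omega}=\varphi$. It is smooth outside a relatively closed set of zero $\cH^{2n-1}$ measure.
\end{cor}

Our second result shows that the exponent in Theorem~\ref{thm:main} cannot be lowered, and that for merely continuous solutions there is no bound on the dimension at all.

\begin{thm}\label{thm:ex}
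Consider \eqref{eq:L} with any constant supercritical phase, or \eqref{eq:MA} with $f=1$, on the unit ball of $\C^n$, $n\geq2$.
\begin{enumerate}
\item For each $\alpha<2n-1$ there is a H\"older continuous solution with $\dim_{\cH}S(u)>\alpha$.
\item Let $\omega:(0,1]\to[1,\infty)$ be nonincreasing, with $\omega(r)\to\infty$ as $r\to0$. There is a continuous solution such that $S(u)$ carries a nonzero measure $\mu$ with $\mu(B_r(z))\leq r^{2n}\omega(r)$ for all $z$ and all $r\leq\frac12$. Taking $\omega=1+\log\frac1r$ gives $\dim_{\cH}S(u)=2n$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:main} is the complex counterpart of Mooney's theorem \cite{M} that the singular set of a solution of the real Monge-Amp\`ere equation has zero $\cH^{n-1}$ measure. Applied to functions of ${\rm Re}\,z$, it recovers that statement for smooth positive densities. Mooney's proof uses the geometry of convex sections, which is not available here; see \cite{Hu} for convex solutions of real Hessian equations.

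The complex literature has concentrated on conditions which make $S(u)$ empty. B\l ocki-Dinew \cite{BD} treat \eqref{eq:MA} when $u\in W^{2,p}$ with $p>n(n-1)$, and Deng-Hu-Huang-Liu-Sheng-Zhang \cite{DHH} when $u\in C^{1,\alpha}$ with $\alpha>1-\frac2n$. Further interior estimates appear in \cite{CHS,HS,JLZ}. The size of minimum sets is studied in \cite{DD,CM}. In the other direction, Wang-Wang \cite{WW} construct singular solutions of \eqref{eq:MA}, including a bounded one which is discontinuous almost everywhere. We are not aware of a published bound on the size of $S(u)$ for either equation.

The proof of Theorem~\ref{thm:main} compares $u$ with the largest $\cC$-subsolution $v$ having the same boundary values. We use this term in the sense of Sz\'ekelyhidi \cite{Sz}, following Guan \cite{G}; for \eqref{eq:MA} it simply means psh. There are two steps. In \S\ref{sec:mp} we show that $u$ is smooth wherever $u<v$. This combines a second order estimate of the kind used by Yau \cite{Y} with smooth approximations whose Hessians grow only polynomially, and it is here that H\"older continuity is needed. As in Shankar-Yuan \cite{SY}, Savin's theorem \cite{Sa} controls the approximations on the regular set. In \S\ref{sec:size} we observe that $v-u$ is a nonnegative supersolution of a linear equation in divergence form. This equation is very degenerate, but the largest eigenvalue of its coefficient matrix and the reciprocal of the smallest are both integrable. Moser's test function \cite{Mo} then bounds $\log(v-u)$ in $W^{1,1}$, so that $v=u$ only on a set of zero $1$-capacity. For \eqref{eq:L}, both steps use the concavity found in \cite{CPW}. We do not treat the critical phase $h=(n-2)\frac\pi2$.

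Theorem~\ref{thm:ex} is proved in \S\ref{sec:ex}. For part (2) we repeatedly push a solution down along thin families of analytic discs, which are supplied by Poletsky's theorem \cite{P}.

\section{The Angle Operator and its Limit at Infinity}\label{sec:alg}

Theorem~\ref{thm:main} is local, and the form of each equation is preserved by $u\mapsto r^{-2}u(z_0+rz)$. We may thus assume that $u\in C^\beta(\overline{B_7})$ is a solution, where $0<\beta<1$, and that $h$ or $f$ is smooth on $\overline{B_7}$. Fix $\delta\in(0,\frac\pi4]$ with $(n-2)\frac\pi2+\delta\leq h\leq n\frac\pi2-\delta$. The letters $C,c$ denote positive constants depending on these data.

We write $F$ for the sum of the arctangents of the eigenvalues of a Hermitian matrix of any size. For an $n\times n$ Hermitian matrix $X$ and a unit vector $\xi$, set
\[
\gamma(X,\xi)=F(X|_{\xi^\perp})+\frac\pi2-h(z).
\]
We attach two sets of matrices to each point $z$:
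\[
\begin{aligned}
&\cK_z=\{F(X)\geq h(z)\},&&\cC_z=\{\gamma(X,\xi)\geq0\text{ for all }\xi\}&&\text{for \eqref{eq:L}},\\
&\cK_z=\{X\geq0,\ \det X\geq f(z)\},&&\cC_z=\{X\geq0\}&&\text{for \eqref{eq:MA}}.
\end{aligned}
\]
That $u$ is a viscosity solution means that the complex Hessian of a $C^2$ function touching $u$ at $z$ lies in $\cK_z$ if it touches from above, and outside the interior of $\cK_z$ if it touches from below.

We use the following facts from \cite[Lemmas 2.1, 2.2 and \S4.1]{CPW}, for $k=n$ and $k=n-1$ (they are elementary for $k=1$). The $k\times k$ Hermitian matrices with $F\geq(k-2)\frac\pi2+\delta$ form a convex set, on which $G=-e^{-aF}$ is concave if $a$ is large. Their eigenvalues satisfy
\begin{equation}\label{eq:facts}
\la_k\geq-C_0,\qquad \la_p+\la_q\geq0\ \ (p\neq q),\qquad \sum_p\frac1{\la_p}\leq-\tan\delta\ \text{ if }\la_k<0 .
\end{equation}
If moreover $F(X)\leq k\frac\pi2-\frac\delta2$, then $\la_k$ is also bounded above, and so
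\begin{equation}\label{eq:speed}
\frac{d}{d\tau}\Big|_{\tau=0}F(X+\tau I)\geq c .
\end{equation}

Let $g=-e^{-ah}$ for \eqref{eq:L} and $g=f^{1/n}$ for \eqref{eq:MA}. The sets above depend on $z$ only through $t=g(z)$. We also denote them by $\cK(t)$ and $\cC(t)$, with $t$ in the range of $g$. Finally, put $m(X)=\la_1(X)+C_0+1$.

\begin{lem}\label{lem:sets}
Let $\cE$ be either $\cK$ or $\cC$.
\begin{enumerate}
\item The set $\{(X,t):X\in\cE(t)\}$ is closed and convex, and $\cK(t)\subset\cC(t)\subset\{X\geq-C_0I\}$.
\item If $X\in\cE(t)$ and $M\geq C|t-t'|I$, then $X+M\in\cE(t')$.
\item If $A\in\del\cK_z$, then $A-c\,m(A)^{-n}I\in\cC_z$.
\end{enumerate}
\end{lem}
\begin{proof}
For \eqref{eq:MA} use Minkowski's determinant inequality and $\la_n\geq f\la_1^{1-n}$. For \eqref{eq:L}, the two sets are given by $G(X)\geq t$ and by $G(X|_{\xi^\perp})\geq e^{a\pi/2}t$ for all $\xi$, which shows convexity. The lower bound in (1) follows from \eqref{eq:facts}, and (2) from \eqref{eq:speed}.

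If $A\in\cK_z$, its block diagonal part with respect to $\C\xi\oplus\xi^\perp$ is the average of $A$ and a unitary conjugate of $A$. It therefore lies in $\cK_z$, which means that
\begin{equation}\label{eq:gap}
\gamma(A,\xi)\geq\arccot A(\xi,\xi)>0 .
\end{equation}
Thus $\cK_z\subset\cC_z$. Subtracting $\theta I$ lowers $\gamma$ by at most $n\theta$, so (3) follows as well.
\end{proof}

For $A\in\del\cK_z$ let $T$ be the derivative at $A$ of $F$ or of $\log\det$, respectively. Thus $T=(I+A^2)^{-1}$ or $T=A^{-1}$. In both cases $\tr T\geq c$, because $|\la_n|\leq C$. The next lemma is a quantitative form of the property of subsolutions used in \cite{G,Sz,CPW}.

\begin{lem}\label{lem:barrier}
Let $A\in\del\cK_z$ have $\la_1\geq1$, and let $X\in\cC_z$. Then
\[
\tr\big(T(X-A)\big)\geq-C\la_1^{-1/n}\tr T .
\]
\end{lem}
\begin{proof}
For \eqref{eq:MA} the left side is at least $-n$, while $\tr T\geq c\la_1^{1/(n-1)}$. For \eqref{eq:L}, diagonalize $A$ and let $X'=X|_{e_1^\perp}$. By \eqref{eq:speed},
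\[
F(X'+\la_1^{-1}I)\geq h-\frac\pi2+\frac c{\la_1}.
\]
Hence the block matrix $\hat X=\diag(C\la_1,X'+\la_1^{-1}I)$ lies in $\cK_z$, and convexity gives $\tr(T(\hat X-A))\geq0$. Since $T$ is diagonal, $T\leq I$ and $T_{11}\leq\la_1^{-2}$, we obtain
\[
\tr\big(T(X-A)\big)\geq-T_{11}(C\la_1+C_0)-\frac n{\la_1}\geq-\frac C{\la_1}.\qedhere
\]
\end{proof}

The divergence structure comes from the polynomial form of the equations. Let
\[
P(X)={\rm Im}\big(e^{-\sqrt{-1}h}\det(I+\sqrt{-1}X)\big)\quad\text{or}\quad P(X)=\det X-f,
\]
respectively. Then $P=0$ on $\del\cK_z$. We write $P'(X)$ for the Hermitian matrix of first derivatives of $P$.

\begin{lem}\label{lem:div}
Let $A\in\del\cK_z$ and $X\in\del\cC_z$, and define
\[
A_\tau=(1-\tau)A+\tau X,\qquad N=\int_0^1P'(A_\tau)\,d\tau,\qquad \Sigma=\det\big(A+X+(2C_0+1)I\big).
\]
For \eqref{eq:L} let $Y$ be the derivative of $N$ with respect to the parameter $h$, with $A$ and $X$ held fixed. For \eqref{eq:MA} let $Y=0$. Then
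\[
\tr\big(N(X-A)\big)\leq-c,\qquad c\,\Sigma^{-1}I\leq N\leq C\Sigma I,\qquad Y^2\leq C\Sigma N .
\]
\end{lem}
\begin{proof}
The first quantity equals $P(X)$, which is $-f$ for \eqref{eq:MA}. For \eqref{eq:L}, consider a diagonal matrix in $\cC_z$ with entries $\la_i$. Put $V=\prod_j\sqrt{1+\la_j^2}$ and $V_i=V/\sqrt{1+\la_i^2}$, and let $\gamma_i\in[0,\pi-\delta]$ be the value of $\gamma$ at $e_i$. At this matrix
\begin{equation}\label{eq:Pprime}
P=V\sin(F-h),\qquad P'=\diag(V_i\sin\gamma_i),\qquad \del_hP'=-\diag(V_i\cos\gamma_i).
\end{equation}
By interlacing, $\gamma(X,\cdot)$ is smallest at an eigenvector for the largest eigenvalue. So $\gamma_1=0$ at $X\in\del\cC_z$, and $P(X)=-V_1\leq-1$.

In both cases $P'\geq0$ on the convex set $\cC_z$. A nonnegative polynomial of degree less than $n$ on $[0,1]$ is bounded by a dimensional constant times its integral. Applying this to $P'(A_\tau)(\xi,\xi)$ gives
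\begin{equation}\label{eq:poly}
P'(A_\tau)\leq CN,\qquad 0\leq\tau\leq1 .
\end{equation}
Now $P'(A)$ equals $V(I+A^2)^{-1}$ or $fA^{-1}$, and so $P'(A)\geq c(1+|A|)^{-1}I\geq c\Sigma^{-1}I$. This is the lower bound for $N$. The upper bound holds because $0\leq A_\tau+C_0I\leq A+X+2C_0I$, whence $V(A_\tau)\leq C\Sigma$.

It remains to bound $Y$ for \eqref{eq:L}. Let $\tau\leq\frac12$, and let $\xi$ be a unit eigenvector of $A_\tau$ with eigenvalue $\la_i$. Concavity of $G$ on $\xi^\perp$ gives
\[
1-e^{-a\gamma(A_\tau,\xi)}\geq\tfrac12\big(1-e^{-a\gamma(A,\xi)}\big).
\]
Also $A(\xi,\xi)\leq2\la_i+C$. By \eqref{eq:gap} we get $\gamma(A_\tau,\xi)\geq c(1+\la_i^2)^{-1/2}$. Then \eqref{eq:Pprime} and \eqref{eq:poly} imply
\[
\big(\del_hP'(A_\tau)\big)^2\leq CV(A_\tau)P'(A_\tau)\leq C\Sigma N,\qquad 0\leq\tau\leq\tfrac12 .
\]
Since $\del_hP'(A_\tau)$ is a polynomial in $\tau$ of degree less than $n$, its integral $Y$ is a fixed linear combination of its values at $n$ points of $[0,\frac12]$. The bound for $Y$ follows.
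\end{proof}

\section{A Maximum Principle on the Singular Set}\label{sec:mp}

We will use two known regularity results.

\smallskip
\noindent(R1) A $C^{1,1}$ function $w$ with $w\ij\in\del\cK_z$ almost everywhere is smooth. Its derivatives satisfy interior bounds depending only on $\sup|w|$, $\sup|w\ij|$ and the equation. This is the Evans-Krylov theorem in the form used in \cite{W,TWWY} and \cite[\S4.4]{CPW}, followed by Schauder theory.

\smallskip
\noindent(R2) If solutions $w_k$ converge uniformly on an open set to a smooth solution, then $D^2w_k$ is bounded on each compact subset, uniformly for large $k$. This is Savin's small perturbation theorem \cite{Sa}, applied to the difference.

\subsection{Approximation}
For $\cE=\cK$ or $\cC$, call $\varphi$ an \emph{$\cE$-subsolution} if it is locally semiconvex and $\varphi\ij\in\cE_z$ almost everywhere. The maximum of two $\cE$-subsolutions is an $\cE$-subsolution. Let $\varrho_r$ be a radial mollifier supported in $B_r$. The singular part of the Hessian of a semiconvex function is nonnegative, so Lemma~\ref{lem:sets} and Jensen's inequality give
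\begin{equation}\label{eq:moll}
(\varphi*\varrho_r)\ij\in\cE(g*\varrho_r).
\end{equation}
In particular $\varphi*\varrho_r+Cr^2|z|^2$ is a smooth $\cE$-subsolution.

Property \eqref{eq:moll} passes to uniform limits. By sup-convolution, it holds with $\cE=\cK$ for every continuous viscosity subsolution. Adding a small multiple of $|z|^2$ to the mollification produces a strict test function. Hence the comparison principle holds between such subsolutions and viscosity supersolutions.

Taking $\varphi=u$ and $r=c\epsilon^{1/\beta}$, we obtain for small $\epsilon>0$ smooth $\cK$-subsolutions $u_\epsilon$ on $\overline{B_6}$ with
\begin{equation}\label{eq:ueps}
|u_\epsilon-u|\leq\epsilon,\qquad |D^2u_\epsilon|\leq C\epsilon^{-2/\beta}.
\end{equation}

\begin{lem}\label{lem:env}
Let $0\leq\psi\in C_c^\infty(B_4)$. Let $\mathcal F$ be the family of $\cE$-subsolutions $\varphi$ on $B_6$ with $u_\epsilon\leq\varphi\leq u_\epsilon+\psi$, and let $v=\sup\mathcal F$. Then $v\in\mathcal F$ and $|D^2v|\leq C(\psi)\epsilon^{-2/\beta}$. Moreover $v\ij\in\del\cE_z$ almost everywhere on $\{v<u_\epsilon+\psi\}$.
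\end{lem}
\begin{proof}
Let $H=1+\sup|D^2(u_\epsilon+\psi)|$. For $\varphi_1,\varphi_2\in\mathcal F$ and $|y|\leq1$, consider on $B_5$ the function
\[
\varphi=\tfrac12\big(\varphi_1(z+y)+\varphi_2(z-y)\big)+C|y|^2(|z|^2-25)-H|y|^2 .
\]
It is an $\cE$-subsolution, by Lemma~\ref{lem:sets} and $g(z+y)+g(z-y)=2g(z)+O(|y|^2)$. It lies below $u_\epsilon+\psi$, and so below $u_\epsilon$ near $\del B_5$. Thus $\max(\varphi,u_\epsilon)$, extended by $u_\epsilon$, belongs to $\mathcal F$. Taking suprema,
\[
v(z+y)+v(z-y)-2v(z)\leq CH|y|^2\quad\text{on }B_5 .
\]
Being bounded, $v$ is therefore semiconcave and continuous. By Dini's theorem it is a uniform limit of members of $\mathcal F$, so it satisfies \eqref{eq:moll}. In particular $\Delta v\geq-C$, and it follows that $|D^2v|\leq CH$. Letting $r\to0$ in \eqref{eq:moll} shows that $v\in\mathcal F$.

Suppose $v$ has a second order Taylor polynomial $q$ at $z_0$, that $v(z_0)<(u_\epsilon+\psi)(z_0)$, and that $q\ij$ is interior to $\cE_{z_0}$. Choose $\theta$ small and then $r$ small. Replacing $v$ in $B_r(z_0)$ by
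\[
\max\big(v,\ q-\theta|z-z_0|^2+\tfrac12\theta r^2\big)
\]
gives a larger member of $\mathcal F$, which is impossible.
\end{proof}

Apply the lemma with $\cE=\cK$ and a fixed $\psi$ which is at least $1$ on $B_3$, and call the result $w_\epsilon$. The comparison principle gives $w_\epsilon\leq u+\epsilon$, so the obstacle is not touched in $B_3$ when $\epsilon$ is small. By (R1), $w_\epsilon$ is a smooth solution in $B_3$. Writing $m(w)$ for $m(w\ij)$, we have
\begin{equation}\label{eq:weps}
|w_\epsilon-u|\leq\epsilon,\qquad m(w_\epsilon)\leq C\epsilon^{-2/\beta}.
\end{equation}

\subsection{Second Order Estimate}

\begin{lem}\label{lem:C2}
Let $w$ be a smooth solution, and let $v$ be a smooth function with $v\ij-\theta I\in\cC_z$, where $0<\theta\leq1$. Let $b\geq1$. At any interior local maximum of $\log m(w)+b(v-w)$ we have $m(w)\leq C\theta^{-n}$. The constant $C$ depends only on the equation.
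\end{lem}
\begin{proof}
Diagonalize $w\ij$ at the point in question. We may assume that $\la_1$ is large. Put $C_1=C_0+1$ and $L=\sum_iT_{ii}\del_i\del_{\bar i}$. We claim that
\begin{equation}\label{eq:jacobi}
Lw_{1\bar1}\geq\frac1{\la_1+C_1}\sum_iT_{ii}|w_{1\bar1i}|^2-C .
\end{equation}
For \eqref{eq:MA} this follows from $Lw_{1\bar1}=(\log f)_{1\bar1}+\sum_{p,q}|w_{p\bar q1}|^2/(\la_p\la_q)$ by keeping the terms with $q=1$. For \eqref{eq:L}, two differentiations give
\[
Lw_{1\bar1}=h_{1\bar1}+\sum_{p,q}\frac{\la_p+\la_q}{(1+\la_p^2)(1+\la_q^2)}|w_{p\bar q1}|^2 .
\]
The terms with $p\neq q$ are nonnegative by \eqref{eq:facts}. For $i\geq2$, the term $(p,q)=(i,1)$ dominates the $i$-th term in \eqref{eq:jacobi}, since
\[
(\la_1+\la_i)(\la_1+C_1)\geq(\la_1-C_0)(\la_1+C_0+1)\geq1+\la_1^2 .
\]

Set $a_p=w_{p\bar p1}/(1+\la_p^2)$, so that $\sum_pa_p=h_1$. The terms with $p=q$ add up to $2\sum_p\la_p|a_p|^2$, and the term $i=1$ in \eqref{eq:jacobi} is at most $\la_1|a_1|^2$. It thus suffices to show $\sum_p\mu_p|a_p|^2\geq-C$, where $\mu_1=\la_1/2$ and $\mu_p=\la_p$ for $p\geq2$. This is clear if $\la_n\geq0$. Otherwise let $\sigma=\frac12\tan\delta$. For large $\la_1$, \eqref{eq:facts} gives $\sigma+\sum_{p<n}\mu_p^{-1}\leq|\mu_n|^{-1}$. By the Cauchy-Schwarz inequality,
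\[
|\mu_n||a_n|^2=|\mu_n|\Big|h_1-\sum_{p<n}a_p\Big|^2\leq\frac{|h_1|^2}\sigma+\sum_{p<n}\mu_p|a_p|^2 .
\]
This proves \eqref{eq:jacobi}.

The smooth function $\log(w_{1\bar1}+C_1)+b(v-w)$ has a local maximum at the same point. From \eqref{eq:jacobi} and Lemma~\ref{lem:barrier} we obtain
\[
0\geq-\frac C{\la_1}+b\big(\theta-C\la_1^{-1/n}\big)\tr T .
\]
As $\tr T\geq c$ and $b\geq1$, this forces $\la_1\leq C\theta^{-n}$.
\end{proof}

\subsection{The Maximum Principle}
Write $S=S(u)$.

\begin{prop}\label{prop:mp}
Let $v$ be a $\cC$-subsolution on $B_3$. Then
\[
v-u\leq\max_{\del B_2}(v-u)\quad\text{on }S\cap B_2 .
\]
\end{prop}
\begin{proof}
Suppose not. Mollify $v$, and add a small multiple of $|z|^2$ and a constant. We may then assume that $v$ is smooth on $\overline{B_2}$, that $v\ij-\theta I\in\cC_z$ for some $\theta\in(0,1]$, and that $\phi=v-u$ satisfies
\[
\phi<0\ \text{ on }\del B_2,\qquad M:=\max_{S\cap\overline{B_2}}\phi>0 .
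\]
Let $x_0\in S$ be a point where $\phi=M$. We will show that $u$ is smooth near $x_0$. Constants in this proof may depend on $v$ and $x_0$, but not on $\epsilon$.

\emph{Step 1: a bound with a small exponent.} Let $\sigma=\beta/(8n)$ and $D=B_2\cap\{0<\phi<(1+\sigma)M\}$. Consider on $\overline D$ the function
\[
Q=\log m(w_\epsilon)+b(v-w_\epsilon),\qquad b=\frac2{\beta M}\log\frac1\epsilon .
\]
For small $\epsilon$ we have $b\geq1$ and $b|w_\epsilon-u|\leq1$. Where $\phi=0$, \eqref{eq:weps} gives $Q\leq bM+C$. The set $\{\phi=(1+\sigma)M\}$ is compact and disjoint from $S$, so $m(w_\epsilon)\leq C$ there by (R2). At an interior maximum of $Q$ we have $m(w_\epsilon)\leq C$ by Lemma~\ref{lem:C2}. Hence $Q\leq(1+\sigma)bM+C$ on $\overline D$.

Choose a ball $B$ centered at $x_0$, of radius at most $1$, on which $|\phi-M|<\sigma M$. There $\log m(w_\epsilon)\leq2\sigma bM+C$, that is,
\begin{equation}\label{eq:small}
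m(w_\epsilon)\leq C\epsilon^{-1/(2n)}\quad\text{on }B,\text{ for all }\epsilon\leq\epsilon_0 .
\end{equation}

\emph{Step 2: a uniform bound.} By \eqref{eq:small} and Lemma~\ref{lem:sets}(3) there is $c_1\in(0,1)$, which we take small, such that
\begin{equation}\label{eq:slack}
(w_\epsilon)\ij-2c_1\sqrt\epsilon\,I\in\cC_z\quad\text{on }B,\text{ for all }\epsilon\leq\epsilon_0 .
\end{equation}
Fix $\epsilon\leq\epsilon_0$. Let $z_0$ maximize ${\rm dist}(z,\del B)^{2n}m(w_\epsilon)$ over $\overline B$, and put $d={\rm dist}(z_0,\del B)$ and $\Lambda=m(w_\epsilon)(z_0)$. We claim that $\Lambda\leq Cd^{-2n}$. Define
\[
\epsilon'=\Big(\frac{c_1d^2}{32}\Big)^2\leq\epsilon_0,\qquad \theta'=c_1\sqrt{\epsilon'}=\frac{c_1^2d^2}{32},\qquad\text{so that}\quad 2\epsilon'=\frac{\theta'd^2}{16}.
\]
If $\epsilon\geq\epsilon'$, the claim follows from \eqref{eq:small}. Otherwise $|w_{\epsilon'}-w_\epsilon|\leq\theta'd^2/16$. By \eqref{eq:slack}, the function $v'=w_{\epsilon'}-\theta'|z-z_0|^2$ satisfies $v'\ij-\theta'I\in\cC_z$. Consider on $\overline{B_{d/2}(z_0)}$
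\[
Q'=\log m(w_\epsilon)+\frac{16n}{\theta'd^2}(v'-w_\epsilon).
\]
The second term is at most $n$ everywhere, at least $-n$ at $z_0$, and at most $-3n$ on the boundary. Since $m(w_\epsilon)\leq2^{2n}\Lambda$ on this ball, on the boundary we have
\[
Q'\leq\log\Lambda+2n\log2-3n<\log\Lambda-n\leq Q'(z_0).
\]
The maximum of $Q'$ is therefore interior, and Lemma~\ref{lem:C2} gives $\log\Lambda-n\leq\log(C\theta'^{-n})+n$. This proves the claim.

Thus $(w_\epsilon)\ij$ is bounded near $x_0$, uniformly in $\epsilon$. By (R1), $u$ is smooth near $x_0$, a contradiction.
\end{proof}

\section{The Size of the Singular Set}\label{sec:size}

\subsection{Proof of Theorem~\ref{thm:main}}
Fix $0\leq\psi\in C_c^\infty(B_2)$ with $\psi>\osc u+4C_0+2$ on $B_1$. Let $v_\epsilon$ be the envelope of Lemma~\ref{lem:env} for $\cE=\cC$ and this $\psi$. The function $v_\epsilon+C_0|z|^2$ is psh, and $v_\epsilon=u_\epsilon$ on $\del B_2$. So $v_\epsilon\leq\sup u_\epsilon+4C_0$ in $B_2$, and the obstacle is not touched in $B_1$. Almost everywhere in $B_1$ we therefore have
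\[
A:=(w_\epsilon)\ij\in\del\cK_z,\qquad X:=(v_\epsilon)\ij\in\del\cC_z .
\]
Set $\chi=v_\epsilon-w_\epsilon+3\epsilon$. From \eqref{eq:ueps}, \eqref{eq:weps} and Proposition~\ref{prop:mp},
\begin{equation}\label{eq:chi}
\epsilon\leq\chi\leq C\ \text{ in }B_1,\qquad \chi\leq5\epsilon\ \text{ on }S\cap B_1 .
\end{equation}

\begin{prop}\label{prop:log}
We have $\|\log\chi\|_{W^{1,1}(B_{1/2})}\leq C$, with $C$ independent of $\epsilon$.
\end{prop}
\begin{proof}
Let $N$, $Y$ and $\Sigma$ be as in Lemma~\ref{lem:div}. The function $\Sigma$ is the Monge-Amp\`ere density of $w_\epsilon+v_\epsilon+(2C_0+1)|z|^2$, which is psh and uniformly bounded on $B_2$. The Chern-Levine-Nirenberg inequality gives
\begin{equation}\label{eq:CLN}
\int_{B_1}\Sigma\leq C .
\end{equation}
The polynomial $P$ is a linear combination of the elementary symmetric functions $\sigma_k$. For every $C^{1,1}$ function $\varphi$, the matrices $\sigma_k'(\varphi\ij)$ are weakly divergence free. Only the coefficients of the combination contribute to the divergence of $N$, and so $\del_iN^{i\bar j}=h_iY^{i\bar j}$ weakly. For \eqref{eq:MA} the right side is zero.

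Let $\ell=\log\chi$ and $|\del\ell|_N^2=N^{i\bar j}\ell_i\ell_{\bar j}$. Lemma~\ref{lem:div} says that $N^{i\bar j}\chi\ij\leq-c$, hence
\[
|\del\ell|_N^2+\frac c\chi\leq-N^{i\bar j}\ell\ij .
\]
Take $\eta\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. Multiply by $\eta^2$, integrate by parts, and use $N\leq C\Sigma I$ and $Y^2\leq C\Sigma N$:
\[
\begin{aligned}
\int\eta^2\Big(|\del\ell|_N^2+\frac c\chi\Big)&\leq\int\big(2\eta\eta_iN^{i\bar j}+\eta^2h_iY^{i\bar j}\big)\ell_{\bar j}\\
&\leq\frac12\int\eta^2|\del\ell|_N^2+C\int_{B_1}\Sigma .
\end{aligned}
\]
By \eqref{eq:CLN}, both $|\del\ell|_N^2$ and $1/\chi$ have bounded integral over $B_{1/2}$. The second bound controls $\int_{B_{1/2}}|\ell|$. Finally, $N\geq c\Sigma^{-1}I$ gives
\[
\int_{B_{1/2}}|\del\ell|\leq C\Big(\int_{B_{1/2}}|\del\ell|_N^2\Big)^{1/2}\Big(\int_{B_{1/2}}\Sigma\Big)^{1/2}\leq C .\qedhere
\]
\end{proof}

Let $Z=S\cap\overline{B_{1/4}}$, and let $0\leq\eta\in C_c^\infty(B_{1/2})$ equal $1$ near $\overline{B_{1/4}}$. By \eqref{eq:chi}, the Lipschitz function $\eta|\log\chi|/|\log6\epsilon|$ exceeds $1$ in a neighbourhood of $Z$. By Proposition~\ref{prop:log}, its $W^{1,1}$ norm is at most $C/|\log6\epsilon|$. Letting $\epsilon\to0$, we see that $Z$ has zero $1$-capacity in $\mathbb R^{2n}$. A compact set of zero $1$-capacity has zero $\cH^{2n-1}$ measure \cite[\S5.6.3]{EG}. A countable covering of $\Omega$ completes the proof of Theorem~\ref{thm:main}.\qed

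\subsection{Proof of Corollary~\ref{cor:dir}}
Let $\varphi\in C^\beta(\del\Omega)$, and let $\rho$ be a strictly psh defining function of $\Omega$. Take $\varphi_k\in C^\infty(\overline\Omega)$ converging uniformly to $\varphi$ on $\del\Omega$. For large $C_k$ the function $\varphi_k+C_k\rho$ is a subsolution, so \cite[Theorem 1.2]{CPW} gives a smooth solution with boundary values $\varphi_k$. By the comparison principle these converge uniformly to a solution $u$, which is unique.

By \cite{BT} there are psh functions $b_1,b_2\in C^{\beta/2}(\overline\Omega)$ with boundary values $\varphi$ and $-\varphi-C_0|z|^2$. Since $b_1+C\rho$ is a subsolution and $u+C_0|z|^2$ is psh,
\[
b_1+C\rho\leq u\leq-b_2-C_0|z|^2 .
\]
Thus $|u(z+y)-u(z)|\leq C|y|^{\beta/2}$ on the boundary of $\Omega\cap(\Omega-y)$. By Lemma~\ref{lem:sets}(2), $u(z+y)+C|y||z|^2$ is a subsolution on this set. Comparing it with $u$ shows that $u\in C^{\beta/2}(\overline\Omega)$, and Theorem~\ref{thm:main} applies.\qed

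\section{Examples}\label{sec:ex}

It is enough to prove Theorem~\ref{thm:ex} for $\det u\ij=1$ in $\C^2$. Indeed, let $u(z_1,z_2)$ solve this equation, and let $z'=(z_3,\dots,z_n)$. Then $u+|z'|^2$ solves \eqref{eq:MA} in $\C^n$. Given a supercritical constant $h$, choose $a$ with $\Theta=h-(n-2)\arctan a\in(0,\pi)$. Then
\[
\frac{u}{\sin\Theta}-(|z_1|^2+|z_2|^2)\cot\Theta+a|z'|^2
\]
solves \eqref{eq:L}. For smooth $u$ these are direct computations, and in general $u$ is locally a uniform limit of smooth solutions \cite{CKNS}. In both cases the singular set is $S(u)\times\C^{n-2}$, and for part (2) we take the product of $\mu$ with a small multiple of Lebesgue measure.

From now on $p=(z,w)$ denotes a point of $\C^2$, and $D(w,r)$ a disc in $\C$. The notation is independent of the previous sections. We use the standard results of Bedford-Taylor \cite{BT,BT2} on the Dirichlet problem and the comparison principle.

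\subsection{H\"older Continuous Solutions}
Let $E\subset[-\frac12,\frac12]\subset\C$ be a self-similar Cantor set of dimension $\kappa<1$, and let $d={\rm dist}(\cdot,E)$. Then $\int_{D(w,r)}d^{-1}\leq Cr$ for all discs. Let $\chi$ be a regularized distance: it is Lipschitz, comparable to $d$, and smooth off $E$ with $|D^2\chi|\leq C/d$. For a large constant $A$, let $\Phi(w)$ be the logarithmic potential with $\Phi_{w\bar w}=A/\chi$ on $D(0,2)$. It is subharmonic and H\"older continuous. On the unit ball put
\[
\underline u=\Phi(w)+|z|^2\chi(w).
\]
Where $w\notin E$ we have $\underline u_{z\bar z}>0$ and
\[
\det\underline u\ij=A+|z|^2\big(\chi\chi_{w\bar w}-|\chi_w|^2\big)\geq1 .
\]
At points with $w\in E$, the psh function $\Phi$ touches $\underline u$ from below. So $\underline u$ is psh, and it is a subsolution.

Let $u$ be the solution with the boundary values of $\underline u$. It is H\"older continuous \cite{BT}, and $u\geq\underline u$. For $w\in E$, the subharmonic function $u(\cdot,w)$ has the constant boundary value $\Phi(w)$ and is at least $\Phi(w)$, so it is constant. Hence every point with $w\in E$ is singular, and $\dim_{\cH}S(u)\geq2+\kappa$. This proves Theorem~\ref{thm:ex}(1).

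\subsection{The Perturbation Lemma}
For $1<R<2$, let $\mathcal S(R)$ be the set of functions in $C(\overline{B_2})$ which are psh in $B_2$ and solve $\det u\ij=1$ in $B_R$. Given $u\in\mathcal S(R)$ and $\delta>0$, let $u^{R,\delta}$ be the largest psh minorant on $B_2$ of the upper semicontinuous function
\[
\varphi=u-\delta\,\mathbf 1_{\{|p|>R\}} .
\]
Define the open set
\[
U(u,R,\delta)=\{p\in B_1:u^{R,\delta}(p)<u(p)\}.
\]
We will see that a change of size $\delta$ in the boundary data can create sharp valleys throughout this set. The point of the lemma is that the same can then be done again, with an arbitrarily small $\delta'$, on a proportion of the set which does not depend on the spacing of the valleys. For a cube $Q$ of side $\ell$, let $Q^*$ be the concentric ball of radius $4\ell$.

\begin{lem}\label{lem:pert}
Let $u\in\mathcal S(R)$, and let $K\subset U(u,R,\delta)$ be a finite union of closed dyadic cubes. There is $\kappa>0$ with the following property. Given $R'\in(1,R)$ and $\delta',\tau>0$, there is $c_*>0$ such that for every sufficiently small dyadic $\ell$ there exist
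\begin{itemize}
\item a function $\tilde u\in\mathcal S(R)$ with $u-\delta\leq\tilde u\leq u$, and
\item a family $\mathcal G$ of dyadic cubes of side $\ell$ in $K$, covering $K$ up to volume $\tau$,
\end{itemize}
such that every $Q\in\mathcal G$ satisfies
\[
\osc_{Q^*}\tilde u\geq\frac\kappa2,\qquad |Q\cap U(\tilde u,R',\delta')|\geq c_*|Q| .
\]
\end{lem}

\begin{proof}
\emph{Step 1: construction of $\tilde u$.} Poletsky's theorem \cite{P} states that $u^{R,\delta}(p)$ is the infimum of the means of $\varphi\circ\gamma$ over the unit circle, among closed analytic discs $\gamma$ in $B_2$ with $\gamma(0)=p$. So for each $p\in K$ there is such a disc on which the mean is less than $u(p)$. Since $\varphi$ is bounded and upper semicontinuous, this inequality survives small perturbations. We may therefore take $\gamma=(\gamma^1,\gamma^2)$ polynomial, with $(\gamma^1)'(0)\neq0$. The map $(a,b)\mapsto\gamma(a)+(0,b)$ is then open at the origin.

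By compactness we find $\kappa>0$, finitely many polynomial discs $\gamma_i$, and radii $r_i\in(0,1)$ with two properties. First, $K$ is covered by the points $\gamma_i(a)+(0,b)$ with $|a|<r_i$ and $|b|<r_i/4$. Second, if $|a|,|b|<r_i$, then the disc $\gamma_i+(0,b)$ lies in $B_2$, and the Poisson integral at $a$ of $\varphi(\gamma_i+(0,b))$ is at most $u(\gamma_i(a)+(0,b))-\kappa$.

Let $f_i$ be a nonzero polynomial vanishing on $\gamma_i(\C)$, normalized so that $|f_i|\leq1$ on $B_3$. For $\epsilon>0$ to be fixed later, put
\[
\phi(p)=\epsilon\ell^2\sum_i\sum_b\log|f_i(p-(0,b))|,
\]
where $b$ runs over the points of the lattice $\frac\ell4\mathbb Z[\sqrt{-1}]$ with $|b|<r_i/2$. Then $\phi$ is psh, $\phi\leq0$, and $\int_{B_2}|\phi|\leq C\epsilon$. Let $\tilde u$ equal $u+\max(\phi,-\delta)$ outside $B_R$, and let it be the solution with these boundary values in $B_R$. By comparison,
\[
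u+\max(\phi,-\delta)\leq\tilde u\leq u,
\]
and so $\tilde u\in\mathcal S(R)$.

Put $\rho=\exp(-2\delta/(\epsilon\ell^2))$. If $b'$ is within $\rho$ of one of the lattice points used for $f_i$, then on the disc $\gamma_i+(0,b')$ we have $\phi\leq\epsilon\ell^2\log(C\rho)\leq-\delta$ for small $\ell$. Hence $\tilde u\leq\varphi$ on this disc. Since $\tilde u$ is subharmonic along it, the two properties above show that for each $(z,w)\in K$ there is $w'$ with
\begin{equation}\label{eq:valley}
|w'-w|\leq\frac\ell4,\qquad \tilde u(z,\cdot)\leq u(z,\cdot)-\kappa\ \text{ on }\overline{D(w',\rho)} .
\end{equation}

\emph{Step 2: the shape of the valleys.} Let $\bar u=\tilde u*\varrho_\ell$ and $\zeta=\bar u-\tilde u$. For small $\ell$ we have $0\leq\zeta\leq2\delta$ on $B_R$. Also $\bar u\geq u+\phi*\varrho_\ell$, and $\det\bar u\ij\geq1$ on $B_{R-\ell}$. Since $\tilde u$ is subharmonic and uniformly bounded on $B_2$,
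\begin{equation}\label{eq:L1}
\int_{B_R}\big(\Delta\tilde u+\ell^{-2}\zeta+\epsilon^{-1}|\phi|\big)\leq C,
\end{equation}
with $C$ independent of $\epsilon$ and $\ell$. By Chebyshev's inequality there is $\Lambda$, also independent of $\epsilon$ and $\ell$, such that the dyadic cubes of side $\ell$ in $K$ satisfy
\begin{equation}\label{eq:good}
\int_{Q^*}\big(\Delta\tilde u+\ell^{-2}\zeta+\epsilon^{-1}|\phi|\big)\leq\Lambda\ell^4,
\end{equation}
apart from some of total volume at most $\tau/2$. We discard those.

Write a remaining cube as a product of squares $Q'\times Q''$. Let $w_0$ be the center of $Q''$, and set $D^*=D(w_0,2\ell)$ and $\hat Q=Q'\times D^*$. On $\hat Q$, \eqref{eq:good} gives $|\phi*\varrho_\ell|\leq C\Lambda\epsilon$ and $\bar u\ij\leq C\Lambda I$. Fix $\epsilon$ so that $C\Lambda\epsilon\leq\kappa/2$. From now on, constants may depend on all the data chosen so far, but not on $\ell$ or on the number $L\geq1$ introduced below. We have
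\begin{equation}\label{eq:ubar}
\bar u\geq u-\frac\kappa2,\qquad cI\leq\bar u\ij\leq CI\qquad\text{on }\hat Q .
\end{equation}

For $z\in Q'$, let $w'=w'(z)$ be given by \eqref{eq:valley} at $(z,w_0)$. Then $\zeta(z,\cdot)\geq\kappa/2$ on $\overline{D(w',\rho)}$. As $\bar u$ is an average of values of $\tilde u$ in $Q^*$, this proves the oscillation bound.

The function $-\zeta(z,w)+C(|w-w'|^2-\ell^2)$ is subharmonic and nonpositive on $D(w',\ell)$, and at most $-\kappa/2$ on $\overline{D(w',\rho)}$. Compare it with a multiple of $\log|w-w'|$ on the annulus between these discs. Since $\log(\ell/\rho)\leq2\delta/(\epsilon\ell^2)$, we get there
\[
\zeta(z,w)\geq\frac{\kappa\epsilon}{4\delta}\,\ell^2\log\frac\ell{|w-w'|}-C\ell^2 .
\]
Given $L\geq1$, we can thus take $\theta=e^{-CL}\leq\frac14$ so that for all small $\ell$,
\begin{equation}\label{eq:deep}
\zeta(z,\cdot)\geq2L\ell^2\quad\text{on }D_z:=D(w',\theta\ell)\subset Q'' .
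\end{equation}

\emph{Step 3: a mass bound.} Let $U'=U(\tilde u,R',\delta')$, $s=\min(\frac12,\frac{\delta'}{8\delta})$ and $R''=\frac12(R+R')$. Mollify $\tilde u^{R',\delta'}$ at a very small scale and subtract $s\ell^2/2$. This gives a smooth psh function $\psi$ on $\overline{B_R}$ with
\[
\tilde u^{R',\delta'}-\tfrac12s\ell^2\leq\psi\leq\tilde u,\qquad \psi\leq\tilde u-\delta'\ \text{ where }|p|\geq R'' .
\]
Put $V=(1-s)\psi+s(\bar u-L\ell^2)$, $e=(V-\tilde u)_+$ and $W=\{e>0\}\cap B_R$. We have
\[
V-\tilde u=(1-s)(\psi-\tilde u)+s(\zeta-L\ell^2).
\]
It follows that $e\leq\zeta$ and $W\subset B_{R''}\cap\{\zeta>L\ell^2\}$. So $|W|\leq C/L$ by \eqref{eq:L1}. With \eqref{eq:deep} it also follows that
\begin{equation}\label{eq:ebig}
e(z,w)\geq\tfrac12sL\ell^2\quad\text{if }z\in Q',\ w\in D_z\text{ and }(z,w)\notin U'.
\end{equation}

The comparison principle, relative to the closed positive current $dd^c\tilde u$, gives
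\[
s\int_Wdd^c\bar u\wedge dd^c\tilde u\leq\int_Wdd^cV\wedge dd^c\tilde u\leq\int_W(dd^c\tilde u)^2=C|W|\leq\frac CL .
\]
By \eqref{eq:ubar}, the integrand on the left is at least $c\Delta\tilde u$ on each $\hat Q$, and these sets have bounded overlap. After discarding further cubes of total volume at most $\tau/2$, we are left with a family $\mathcal G$ on which
\begin{equation}\label{eq:mass}
\int_{W\cap\hat Q}\Delta\tilde u\leq\frac CL\,\ell^4 .
\end{equation}

\emph{Step 4: slices.} Fix $Q\in\mathcal G$. For $z\in Q'$, let $\nu_z$ be the restriction of the measure $\Delta_w\tilde u(z,\cdot)$ to $\{w\in D^*:(z,w)\in W\}$. The function $e(z,\cdot)$ is continuous and nonnegative, and its Laplacian is at least $-\nu_z$ where it is positive. Its sum with the logarithmic potential of $\nu_z$ therefore satisfies the local sub-mean value inequality at every point. That is, $\Delta_we\geq-\nu_z$ on all of $D^*$. For $w\in D_z$ we obtain
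\[
e(z,w)\leq\frac1{\pi\ell^2}\int_{D(w,\ell)}e(z,\cdot)+\frac1{2\pi}\int\log^+\frac\ell{|w-y|}\,d\nu_z(y).
\]
The mean of the logarithm over $w\in D_z$ is at most $\log\frac1\theta+1\leq CL$. Hence the mean of $e(z,\cdot)$ over $D_z$ is at most
\[
I(z):=\ell^{-2}\int_{D^*}\zeta(z,\cdot)+CL\,\nu_z(D^*).
\]
By \eqref{eq:good} and \eqref{eq:mass}, the mean of $I$ over $Q'$ is at most $C_2\ell^2$, where $C_2$ does not depend on $L$. Now fix $L=\max(1,8C_2/s)$. On at least half of $Q'$ we have $I\leq2C_2\ell^2\leq\frac14sL\ell^2$. For such $z$, \eqref{eq:ebig} shows that $(z,w)\in U'$ for at least half of the points $w\in D_z$. Therefore $|Q\cap U'|\geq\frac\pi4\theta^2|Q|$, and $\theta$ is independent of $\ell$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ex}(2)}
Fix radii $R_k\in(1,2)$ decreasing strictly to $1$. We construct functions $u_k\in\mathcal S(R_k)$, numbers $\delta_k>0$, and decreasing finite unions of closed dyadic cubes $K_k\subset U(u_k,R_k,\delta_k)$. We also construct measures $\mu_k$ on $K_k$, with bounded density, such that
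\begin{equation}\label{eq:frost}
\mu_k(Q)\leq\omega(r)|Q|\quad\text{for every dyadic cube }Q\text{ of side }r\leq1 .
\end{equation}
Start with $u_0=|p|^2$ and $\delta_0=5$. The maximum principle gives $u_0^{R_0,\delta_0}<0$ on $B_1$, so $U(u_0,R_0,\delta_0)=B_1$. Let $K_0$ be a dyadic cube in $B_{1/2}$, and let $\mu_0$ be Lebesgue measure on it.

Suppose stage $k$ is complete, and let $M_k$ bound the density of $\mu_k$. Let $\kappa_k$ be given by Lemma~\ref{lem:pert} for $u_k$, $R_k$, $\delta_k$ and $K_k$. Apply the lemma with
\[
R'=R_{k+1},\qquad \delta'=\delta_{k+1}:=\min\Big(\frac{\delta_k}2,\frac{\kappa_k}8\Big),\qquad \tau=\frac{2^{-k-2}|K_0|}{M_k}.
\]
This determines $c_*$. Only now do we choose $\ell=\ell_k\leq2^{-k}$, so small that
\[
\omega(\ell_k)\geq\frac{2M_k}{c_*},\qquad \ell_k^{1/(k+1)}\leq\kappa_k .
\]
Set $u_{k+1}=\tilde u$. For each $Q\in\mathcal G$, choose a finite union $K_Q$ of closed dyadic cubes in $Q\cap U(u_{k+1},R_{k+1},\delta_{k+1})$ with $|K_Q|\geq\frac12c_*|Q|$. Let $K_{k+1}=\bigcup_QK_Q$, and define $\mu_{k+1}$ by spreading the mass $\mu_k(Q)$ uniformly over $K_Q$.

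A dyadic cube of side at least $\ell_k$ gains no mass, and the density of $\mu_{k+1}$ is at most $2M_k/c_*\leq\omega(\ell_k)$. So \eqref{eq:frost} is preserved. The total mass decreases by at most $2^{-k-2}|K_0|$.

The functions $u_k$ converge uniformly to a solution $u$ on $B_1$. A weak limit $\mu$ of the $\mu_k$ has mass at least $|K_0|/2$ and is supported on $K_\infty=\bigcap_kK_k$. By \eqref{eq:frost} it satisfies $\mu(B_r(p))\leq Cr^4\omega(r)$ for $r\leq\frac12$, and we divide it by $C$.

Finally, let $p\in K_\infty$. For each $k$, the point $p$ lies in a cube of the family $\mathcal G$ used at stage $k$. Since $0\leq u_{k+1}-u\leq\sum_{j>k}\delta_j\leq\kappa_k/4$, Lemma~\ref{lem:pert} gives
\[
\osc_{B_{5\ell_k}(p)}u\geq\frac{\kappa_k}4\geq\frac14\,\ell_k^{1/(k+1)} .
\]
Thus $u$ is not H\"older continuous in any neighbourhood of $p$. Hence $K_\infty\subset S(u)$, and the proof is complete.\qed

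\begin{thebibliography}{99}

\bibitem{BT} E. Bedford and B. A. Taylor, \emph{The Dirichlet problem for a complex Monge-Amp\`ere equation}, Invent. Math. 37 (1976).

\bibitem{BT2} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982).

\bibitem{Bl} Z. B\l ocki, \emph{On the regularity of the complex Monge-Amp\`ere operator}, Contemp. Math. 222 (1999).

\bibitem{BD} Z. B\l ocki and S. Dinew, \emph{A local regularity of the complex Monge-Amp\`ere equation}, Math. Ann. 351 (2011).

\bibitem{CKNS} L. Caffarelli, J. J. Kohn, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations II}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{CHS} H. Chen, J. Hu and L. Sheng, \emph{Pogorelov interior estimates and a Liouville theorem for the complex Monge-Amp\`ere equation}, arXiv:2609.18265.

\bibitem{CJY} T. C. Collins, A. Jacob and S.-T. Yau, \emph{$(1,1)$ forms with specified Lagrangian phase: a priori estimates and algebraic obstructions}, Camb. J. Math. 8 (2020).

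\bibitem{CM} T. C. Collins and C. Mooney, \emph{Dimension of the minimum set for the real and complex Monge-Amp\`ere equations in critical Sobolev spaces}, Anal. PDE 10 (2017).

\bibitem{CPW} T. C. Collins, S. Picard and X. Wu, \emph{Concavity of the Lagrangian phase operator and applications}, Calc. Var. Partial Differential Equations 56 (2017).

\bibitem{DHH} J. Deng, J. Hu, L. Huang, J. Liu, L. Sheng and X. Zhang, \emph{An optimal interior $C^{2,\beta}$ estimate for the complex Monge-Amp\`ere equation}, arXiv:2611.41865.

\bibitem{DD} S. Dinew and \.Z. Dinew, \emph{The minimum sets and free boundaries of strictly plurisubharmonic functions}, Calc. Var. Partial Differential Equations 55 (2016).

\bibitem{DDT} S. Dinew, H.-S. Do and T. D. T\^o, \emph{A viscosity approach to the Dirichlet problem for degenerate complex Hessian-type equations}, Anal. PDE 12 (2019).

\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

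\bibitem{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Viscosity solutions to degenerate complex Monge-Amp\`ere equations}, Comm. Pure Appl. Math. 64 (2011).

\bibitem{G} B. Guan, \emph{Second-order estimates and regularity for fully nonlinear elliptic equations on Riemannian manifolds}, Duke Math. J. 163 (2014).

\bibitem{HS} J. Hu and L. Sheng, \emph{Interior $C^2$ estimates and a Liouville theorem for the complex Monge-Amp\`ere equation under a quadratic lower bound}, arXiv:2610.28375.

\bibitem{Hu} X. Hu, \emph{Sharp Hausdorff bounds for the interior singular set of convex $k$-Hessian solutions}, arXiv:2607.28988.

\bibitem{JLZ} X. Jin, J. Liu and X. Zhang, \emph{Interior regularity of real and complex $k$-Hessian equations}, arXiv:2612.06142.

\bibitem{LYZ} N. C. Leung, S.-T. Yau and E. Zaslow, \emph{From special Lagrangian to Hermitian-Yang-Mills via Fourier-Mukai transform}, Adv. Theor. Math. Phys. 4 (2000).

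\bibitem{M} C. Mooney, \emph{Partial regularity for singular solutions to the Monge-Amp\`ere equation}, Comm. Pure Appl. Math. 68 (2015).

\bibitem{Mo} J. Moser, \emph{On Harnack's theorem for elliptic differential equations}, Comm. Pure Appl. Math. 14 (1961).

\bibitem{P} E. A. Poletsky, \emph{Holomorphic currents}, Indiana Univ. Math. J. 42 (1993).

\bibitem{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).

\bibitem{SY} R. Shankar and Y. Yuan, \emph{Regularity for the Monge-Amp\`ere equation by doubling}, arXiv:2311.17291.

\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Fully non-linear elliptic equations on compact Hermitian manifolds}, J. Differential Geom. 109 (2018).

\bibitem{TWWY} V. Tosatti, Y. Wang, B. Weinkove and X. Yang, \emph{$C^{2,\alpha}$ estimates for nonlinear elliptic equations in complex and almost complex geometry}, Calc. Var. Partial Differential Equations 54 (2015).

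\bibitem{WY} D. Wang and Y. Yuan, \emph{Hessian estimates for special Lagrangian equations with critical and supercritical phases in general dimensions}, Amer. J. Math. 136 (2014).

\bibitem{WW} J. Wang and W. Wang, \emph{Singular solutions to the complex Monge-Amp\`ere equation II}, arXiv:2610.28606.

\bibitem{W} Y. Wang, \emph{On the $C^{2,\alpha}$ regularity of the complex Monge-Amp\`ere equations}, Math. Res. Lett. 19 (2012).

\bibitem{Y} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation I}, Comm. Pure Appl. Math. 31 (1978).

\end{thebibliography}

\end{document}
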